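\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\Gr{\operatorname{Gr}}
\def\curl{\operatorname{curl}}
\def\divv{\operatorname{div}}
\def\Cal{\mathcal}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[The number of determining modes]{The number of determining modes for the 2D Navier--Stokes equations with translation-bounded external forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We ask how many Fourier modes determine the long-time behaviour of the 2D periodic Navier--Stokes equations when the force depends arbitrarily on time. The classical bound of Jones and Titi is linear in the Grashof number $G$. We show that the correct exponent is $2/3$: one set of $O(G^{2/3}\ln^4G)$ modes is determining for all forces at once, and no set of fewer than $cG^{2/3}$ modes is. For general linear functionals the upper bound holds without the logarithm. The lowest modes are not an optimal choice, since at least $cG^{4/5}$ of them are needed. We also construct a feedback equation which recovers the flow exponentially fast from $O(G^{2/3}\ln^5G)$ modes. The upper bounds combine an $L^1$-type estimate for the difference of two vorticities with inequalities of Kashin type.
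\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}

A basic aim of the theory of dissipative PDEs is to describe their limit dynamics by finitely many parameters, and to count these parameters in terms of the physical data. The model problem is the Navier--Stokes system
\begin{equation}\label{NS}
\Dt u+(u,\nabla)u+\nabla P=\Delta u+g(t),\qquad \divv u=0
\end{equation}
on the torus $\T^2=(\R/2\pi\Z)^2$. The viscosity is scaled to one, so the Grashof number $G$ is the size of $g$ in $L^2$. Kraichnan's theory \cite{Kr} predicts about $G^{2/3}$ degrees of freedom. For time-independent forces the dimension of the global attractor confirms this prediction: it is at most $CG^{2/3}(\ln G)^{1/3}$ by \cite{CFT}, and can be as large as $cG^{2/3}$ by \cite{Liu}.

For time-dependent forces, the uniform attractor is usually infinite-dimensional, and one measures it by Kolmogorov's entropy. This was done by Chepyzhov and Vishik \cite{CV} for translation-compact forces. Xiong, Kostianko, Sun and Zelik \cite{XKSZ}, whose paper is our starting point, treated wide classes of forces which are not translation-compact. In both cases the entropy is bounded by a contribution of the force plus a term $D\log_2\frac1\eb$. So, once the force is known, only finitely many parameters remain. Such estimates do not tell which quantities can serve as these parameters, or how many of them must be observed.

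This is the subject of the theory of \emph{determining modes}, which goes back to Foias and Prodi \cite{FP}. A set of Fourier modes is determining if two solutions with asymptotically equal forces approach each other as soon as these modes of their difference tend to zero. No compactness of the force in time is required. After the estimates of \cite{FMTT}, Jones and Titi \cite{JT} proved in 1993 that the lowest $CG$ modes are determining, and obtained the same order for nodes and volume elements. The same count appears in continuous data assimilation \cite{AOT}. To the best of our knowledge, the order $G$ has not been improved for any force-independent family of observations.

There is a reason for this. The general criteria \cite{CJT,Chu} require $\|w\|_{L^2}\le cG^{-1/2}\|\nabla w\|_{L^2}$ for every $w$ annihilated by the observations. By the min-max principle, this is impossible with fewer than $cG$ functionals. Embedding theorems of Ma\~n\'e or Takens type give smaller numbers, see \cite{KKZ} and references therein. They apply, however, to one fixed autonomous equation, and the admissible functionals depend on its force. The inertial manifolds recently constructed on the sphere \cite{IKX} also concern a fixed stationary force.

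The aim of this paper is to find the true order of the number of determining modes. Let $N_{\rm F}(G)$ be the least number of Fourier modes which are determining for all translation-bounded forces with Grashof number at most $G$. Let $N_{\rm low}(G)$ be the same number when only the lowest modes are allowed, and $N_{\rm lin}(G)$ when arbitrary linear functionals are allowed. We prove that, for large $G$,
\begin{equation}\label{main}
cG^{2/3}\le N_{\rm F}(G)\le CG^{2/3}\ln^4G,\qquad N_{\rm lin}(G)\le CG^{2/3},\qquad N_{\rm low}(G)\ge cG^{4/5}.
\end{equation}
Thus Kraichnan's exponent is the right one for determining modes, but the lowest modes cannot achieve it. Our set consists of all modes with $|k|\lesssim G^{1/3}$ and of a sparse random selection of higher ones.

The mechanism is as follows. The enstrophy balance bounds the gradient of the vorticity by $G$ in the mean square. So there are at most $(G/\lambda^2)^2$ cells of size $1/\lambda$ in which a perturbation of frequency $\lambda$ can be amplified against viscosity. Above the frequency $G^{1/3}$, the difference of two solutions is therefore produced on a sparse set, although we do not know where this set is. An $L^2$ estimate cannot see sparsity. An $L^1$ estimate can, and it is not affected by the transport term.

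To exploit this we use the inequalities between $\ell^2$ and $\ell^1$ norms on subspaces of small codimension. They were discovered by Kashin \cite{Ka} and sharpened in \cite{GG}, and we take them in the form used in compressed sensing \cite{CT,RV,FR}. Sampling different dyadic shells with different densities is also an idea from that field, see \cite{AHPR}. The way we extract a gradient bound from an $L^1$-type estimate is that of Boccardo and Gallou\"et \cite{BG}. Our lower bounds use unstable shear flows, in the tradition of \cite{MS,Liu}.

The paper is organized as follows.

Section \ref{s2} contains the definitions and the known results that we use. In Section \ref{s3} we give a sufficient condition for a family of functionals to be determining (Theorem \ref{Th.abs}) and state its consequence for uniform attractors.

In Section \ref{s4} we verify this condition and obtain the upper bounds in \eqref{main} (Theorem \ref{Th.up}). In Section \ref{s5} we show how to reconstruct the flow from such observations (Theorem \ref{Th.da}).

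The lower bounds are proved in Section \ref{s6} (Theorem \ref{Th.low}). Section \ref{s7} lists the questions which remain open.

\section{Preliminaries. Forces, functionals and dyadic shells}\label{s2}

The torus carries the normalized Lebesgue measure, and $\|\cdot\|_p$ is the norm in $L^p(\T^2)$. Let $H$ be the space of solenoidal $L^2$ vector fields with zero mean. The velocity is recovered from the vorticity $\omega=\curl u$ by $u=\Cal U\omega:=\nabla^\perp\Delta^{-1}\omega$, where $\nabla^\perp=(-\partial_2,\partial_1)$. All vorticities are real and have zero mean.

We consider translation-bounded forces $g\in L^2_b(\R_+,H)$, that is, $\sup_{t\ge0}\|g\|_{L^2(t,t+1;H)}<\infty$, and set
$$
\Gr(g):=\limsup_{t\to\infty}\|g\|_{L^2(t,t+1;H)}.
$$
The following facts are classical, see \cite{CV,Te}. Each $u(0)\in H$ generates a unique weak solution of \eqref{NS}. Locally in $t>0$, its vorticity satisfies
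\begin{equation}\label{reg}
\omega\in C(L^2)\cap L^2(H^1),\qquad \Dt\omega\in L^2(H^{-1}),
\end{equation}
and
$$
\Dt\omega+(u,\nabla)\omega=\Delta\omega+\curl g,\qquad \frac d{dt}\|\omega\|_2^2+\|\nabla\omega\|_2^2\le\|g\|_2^2 .
$$
Let $\Gr(g)\le G$ with $G>0$. By the Poincar\'e and Gronwall inequalities, there is $\tau>0$ such that
\begin{equation}\label{ens}
\|\omega(s)\|_2^2\le4G^2,\qquad \int_s^t\|\nabla\omega(r)\|_2^2\,dr\le6G^2(1+t-s),\qquad t\ge s\ge\tau.
\end{equation}

\begin{definition}\label{Def.det}
Continuous linear functionals $\ell_1,\dots,\ell_N$ on $H$ are \emph{$G$-determining} if the following holds. Whenever $u_1,u_2$ solve \eqref{NS} with forces $g_1,g_2$ such that $\Gr(g_i)\le G$ and $\Gr(g_1-g_2)=0$, and $\ell_n(u_1(t)-u_2(t))\to0$ as $t\to\infty$ for all $n$, then $\|u_1(t)-u_2(t)\|_2\to0$.

A finite set $S=-S\subset\Z^2\setminus\{0\}$ is $G$-determining if the Fourier coefficients $\hat u(k)$, $k\in S$, are $G$-determining. They amount to $\#S$ real functionals.
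\end{definition}

We use a Littlewood--Paley decomposition which starts at an integer frequency $K\ge2$. Fix a radial function $\chi\in C_0^\infty(\{|\xi|<2\})$ equal to one for $|\xi|\le1$. Let $\chi_\lambda$ be the Fourier multiplier with symbol $\chi(k/\lambda)$, and put
$$
\phi_0:=\chi_K\phi,\qquad \phi_j:=(\chi_{2^jK}-\chi_{2^{j-1}K})\phi,\quad j\ge1.
$$
For $j\ge1$, $\phi_j$ belongs to the space $\Cal T_j$ of real trigonometric polynomials with spectrum in $2^{j-1}K\le|k|<2^{j+1}K$. The Bernstein inequalities read
\begin{equation}\label{Ber}
\|\phi_j\|_p\le C\min\{\|\phi\|_p,(2^jK)^{-1}\|\nabla\phi\|_p\},\qquad
\|f\|_q\le C(2^jK)^{\frac2p-\frac2q}\|f\|_p .
\end{equation}
Here $j\ge1$, $f\in\Cal T_j$, $1\le p\le q\le\infty$, and $C$ is an absolute constant.

Finally, let $|\cdot|$ and $|\cdot|_1$ denote the Euclidean and $\ell^1$ norms. An $m\times d$ matrix $A$ is a \emph{restricted isometry of order $s$} if $\frac12|x|^2\le|Ax|^2\le\frac32|x|^2$ for all $x\in\R^d$ with at most $s$ non-zero entries.

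\begin{proposition}\label{Prop.rip}
Let $n\ge2$, $d=n^2$ and $1\le s\le d$. There exist restricted isometries of order $s$ of each of the following two kinds:
\par
{\rm(a)} a real matrix with $m\le Cs\ln(ed/s)$ rows;
\par
{\rm(b)} a scalar multiple of a matrix formed by $m\le Cs\ln^4d$ rows of the discrete Fourier transform on $(\Z/n\Z)^2$, possibly with repetitions.
\end{proposition}

A normalized Gaussian matrix gives (a), see \cite[Theorem 9.2]{FR}. Randomly chosen rows give (b), see \cite{RV} and \cite[Theorem 12.31]{FR}.

\section{Determining functionals: an abstract scheme}\label{s3}

The following condition replaces the usual Poincar\'e inequality on the kernel of the observations.

\begin{definition}\label{Def.sam}
A \emph{sampling scheme of order $K$ with constant $C_0$} is a sequence of linear maps $\Cal L_j:\Cal T_j\to\R^{m_j}$, $j\ge1$, with $m_j=0$ for all large $j$, such that
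\begin{equation}\label{sam}
\|f\|_2\le C_0\,2^{5j/4}\|f\|_1+|\Cal L_jf|,\qquad f\in\Cal T_j,\quad j\ge1.
\end{equation}
The \emph{observations} of $\phi$ are the Fourier coefficients of $\phi_0$ and the vectors $\Cal L_j\phi_j$. We set
$$
[\phi]:=\|\phi_0\|_2+\sum_{j\ge1}|\Cal L_j\phi_j|.
$$
\end{definition}

For $\phi=\curl u$, the observations are at most $16K^2+\sum m_j$ continuous linear functionals of $u\in H$. The point of \eqref{sam} is that its constant does not depend on $K$, whereas \eqref{Ber} gives $C2^jK$. In this section and in Section \ref{s5}, the constants $c,C,c_0,C_1,\dots$ depend only on $C_0$.

\begin{theorem}\label{Th.abs}
There is $C_1$ such that the observations of any sampling scheme of order $K$ with $K^3\ge C_1G$ are $G$-determining.

More precisely, let $u_1,u_2$ solve \eqref{NS} with forces $g_1,g_2$. Let their vorticities satisfy \eqref{reg} for $t\ge\tau$, and let $\omega_2$ satisfy \eqref{ens}. Then $\phi:=\omega_1-\omega_2$ and $h:=g_1-g_2$ satisfy
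\begin{equation}\label{stab}
\|\phi(t)\|_1\le e^{CK^2}\Big(e^{-cK^2(t-\tau)}\|\phi(\tau)\|_1+\sup_{\tau\le s\le t}[\phi(s)]+\|h\|_{L^2_b(\tau,t;H)}\Big).
\end{equation}
\end{theorem}

The $L^1$ norm itself produces no useful dissipation. We therefore work with the even convex function
$$
\beta(s):=2\big(\sqrt{1+|s|}-1\big)^2,\qquad \beta''(s)=(1+|s|)^{-3/2},
$$
which is quadratic near zero and linear at infinity. It satisfies
\begin{equation}\label{beta}
|\beta'|\le2,\qquad |s|-1\le\beta(s)\le2|s|,\qquad \beta(s)\le s\beta'(s)\le2\beta(s).
\end{equation}
The next lemma is the key step.

\begin{lemma}\label{Lem.key}
Let $z\in H^1(\T^2)$ have zero mean, $1\le\int\beta(z)\le2$ and $[z]\le\frac1{4K}$. Then $D:=\int\beta''(z)|\nabla z|^2$ satisfies
\begin{equation}\label{key}
D\ge c_0K^2,\qquad \|\Cal Uz\|_2\le CK^{-2}D^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{beta}, $\frac12\le\|z\|_1\le3$. Put $\rho:=K^{-1}\|\nabla z\|_1$. Then \eqref{Ber} gives $\|z_j\|_1\le C\min\{1,2^{-j}\rho\}$ for $j\ge1$. In particular,
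$$
\tfrac12\le\|z_0\|_2+\sum_{j\ge1}\|z_j\|_1\le\tfrac18+C\rho,
$$
so $\rho\ge c$. Splitting the sum at $2^j\sim\rho$, we also get
\begin{equation}\label{sum}
\sum_{j\ge1}2^{\sigma j}\|z_j\|_1\le C_\sigma\rho^\sigma,\qquad 0<\sigma<1.
\end{equation}

We first bound $z$ in $L^{3/2}$. By interpolation, \eqref{sam} and Young's inequality,
$$
\|z_j\|_{3/2}\le\|z_j\|_1^{1/3}\|z_j\|_2^{2/3}\le C2^{5j/6}\|z_j\|_1+|\Cal L_jz_j|.
$$
Summing and using \eqref{sum} and $\rho\ge c$, we find $\|1+|z|\|_{3/2}\le C\rho^{5/6}$. The Cauchy--Schwarz inequality now yields
$$
K\rho=\|\nabla z\|_1\le D^{1/2}\Big(\int(1+|z|)^{3/2}\Big)^{1/2}\le CD^{1/2}\rho^{5/8}.
$$
Thus
\begin{equation}\label{rho}
\rho^{3/8}\le CK^{-1}D^{1/2},
\end{equation}
and the first inequality in \eqref{key} follows from $\rho\ge c$.

Next, $\|\Cal Uz_0\|_2\le\|z_0\|_2$ and $\|\Cal Uz_j\|_2\le(2^{j-1}K)^{-1}\|z_j\|_2$. Using \eqref{sam} and \eqref{sum} once more, we obtain
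$$
\|\Cal Uz\|_2\le[z]+CK^{-1}\sum_{j\ge1}2^{j/4}\|z_j\|_1\le CK^{-1}\rho^{1/4}\le CK^{-1}\rho^{3/8}.
$$
Together with \eqref{rho}, this gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.abs}]
The difference of the vorticities solves
$$
\Dt\phi+(u_1,\nabla)\phi+(\Cal U\phi,\nabla)\omega_2=\Delta\phi+\curl h .
$$
Fix $T>\tau$ and put $\delta:=\sup_{[\tau,T]}[\phi]$. We shall construct a barrier for $\|\phi\|_1$ on $[\tau,T]$.

\emph{Step 1. A differential inequality.} Let $a(t)>0$ be absolutely continuous with $a\ge4K\delta$. Put
$$
z:=\phi/a,\qquad \Psi(t):=\int\beta(z),\qquad I(t):=\int z\beta'(z).
$$
Since $\beta'$ and $\beta''$ are bounded, \eqref{reg} justifies the chain rule, and $\Psi$ is absolutely continuous. The transport term drops out because $\divv u_1=0$. Integrating the forcing term by parts and using $\beta''\le1$, we get, for almost all $t$,
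$$
\Psi'\le-D+2\|\Cal Uz\|_2\|\nabla\omega_2\|_2+D^{1/2}\frac{\|h\|_2}a-\frac{a'}aI .
$$
If $1\le\Psi(t)\le2$, then Lemma \ref{Lem.key} applies to $z(t)$. By Young's inequality, at such times
\begin{equation}\label{Psi}
\Psi'\le-\frac{c_0}2K^2+C_2K^{-4}\|\nabla\omega_2\|_2^2+\frac{\|h\|_2^2}{a^2}-\frac{a'}aI ,
\end{equation}
and $1\le I\le4$ by \eqref{beta}. Suppose that
\begin{equation}\label{bar}
\frac{a'}a\ge\gamma+\frac{\|h\|_2^2}{a^2},\qquad \gamma(t):=-\frac{c_0}8K^2+C_2K^{-4}\|\nabla\omega_2(t)\|_2^2 .
\end{equation}
Then \eqref{Psi} shows that $\Psi'\le0$ almost everywhere on the set $\{1\le\Psi\le2\}$. Consequently, $\Psi(\tau)\le1$ implies $\Psi\le1$ on $[\tau,T]$. By \eqref{beta}, we then have $\|\phi(t)\|_1\le2a(t)$.

\emph{Step 2. The barrier.} Let
$$
\Gamma(t):=\int_\tau^t\gamma(s)\,ds,\qquad \Lambda(t):=\max_{\tau\le s\le t}e^{\Gamma(t)-\Gamma(s)}.
$$
The function $\Lambda$ is absolutely continuous, $\Lambda\ge1$ and $\Lambda'\ge\gamma\Lambda$. For $a_0>2\|\phi(\tau)\|_1$, define
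$$
a(t)^2:=a_0^2e^{2\Gamma(t)}+(4K\delta)^2\Lambda(t)^2+2\int_\tau^te^{2(\Gamma(t)-\Gamma(s))}\|h(s)\|_2^2\,ds.
$$
Then $a\ge4K\delta$ and $(a^2)'\ge2\gamma a^2+2\|h\|_2^2$, which is \eqref{bar}. Moreover, $\Psi(\tau)\le2\|\phi(\tau)\|_1/a_0\le1$. Hence $\|\phi(T)\|_1\le2a(T)$.

Choose $C_1$ so that $K^3\ge C_1G$ implies $6C_2G^2K^{-4}\le\frac{c_0}{16}K^2$. By \eqref{ens},
$$
\Gamma(t)-\Gamma(s)\le\frac{c_0}{16}K^2\big(1-(t-s)\big),\qquad t\ge s\ge\tau.
$$
Inserting this into the formula for $a(T)$ and letting $a_0\to2\|\phi(\tau)\|_1$, we obtain \eqref{stab} at $t=T$.

\emph{Step 3. The determining property.} In the situation of Definition \ref{Def.det}, \eqref{stab} holds for every large $\tau$. Letting first $t\to\infty$ and then $\tau\to\infty$, we get $\|\phi(t)\|_1\to0$. Finally,
$$
\|u_1-u_2\|_2\le C\|\phi\|_{4/3}\le C\|\phi\|_1^{1/2}\|\phi\|_2^{1/2},
$$
and $\|\phi(t)\|_2$ is bounded by \eqref{ens}. The theorem is proved.
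\end{proof}

We record the consequence for uniform attractors. Let $g\in L^2_b(\R,H)$, and let $\Cal H(g)$ be its hull, the weak closure of its time shifts in $L^2_{loc}(\R,H)$. For $h\in\Cal H(g)$, let $\Cal K_h$ be the set of solutions with force $h$ which are defined and bounded in $H$ on all of $\R$. The uniform attractor is $\bigcup_{h\in\Cal H(g)}\Cal K_h|_{t=0}$, see \cite{CV,XKSZ}.

\begin{corollary}\label{Cor.attr}
Let $\|g\|_{L^2_b(\R,H)}\le G$, and fix a sampling scheme of order $K$ with $K^3\ge C_1G$. Then, for $h_i\in\Cal H(g)$ and $u_i\in\Cal K_{h_i}$, $i=1,2$,
$$
\|\omega_1(0)-\omega_2(0)\|_1\le e^{CK^2}\Big(\sup_{s\le0}[\omega_1(s)-\omega_2(s)]+\|h_1-h_2\|_{L^2_b(\R_-,H)}\Big).
$$
\end{corollary}

Indeed, such solutions satisfy \eqref{ens} for all $s\le t$, and we let $\tau\to-\infty$ in \eqref{stab}. So a point of the uniform attractor is a Lipschitz function of the past of the force and the past of the observations. No compactness of the hull in the strong topology is needed, and the observations do not depend on $g$.

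\section{Application 1. Sparse sets of Fourier modes}\label{s4}

We can now prove the main result of the paper.

\begin{theorem}\label{Th.up}
There is an absolute constant $C$ such that, for every $G\ge2$, there exist
\par
{\rm(a)} a $G$-determining family of at most $CG^{2/3}$ linear functionals;
\par
{\rm(b)} a $G$-determining set $S\subset\Z^2\setminus\{0\}$ with $\#S\le CG^{2/3}\ln^4G$.
\end{theorem}

It is enough to construct sampling schemes with few observations.

\begin{lemma}\label{Lem.sam}
There is an absolute constant $C_0$ such that, for every $K\ge2$, there exist sampling schemes of order $K$ with constant $C_0$ of the following two kinds:
\par
{\rm(a)} $\sum m_j\le CK^2$;
\par
{\rm(b)} all observations of $\curl u$ are linear functions of the coefficients $\hat u(k)$, $k\in S$, where $S=-S$ and $\#S\le CK^2\ln^4K$.
\end{lemma}

\begin{proof}
We recall a standard property of a restricted isometry $A$ of order $s$:
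\begin{equation}\label{nsp}
|x|\le3s^{-1/2}|x|_1+\sqrt2\,|Ax|,\qquad x\in\R^d.
\end{equation}
To see this, write $x=x^0+x^1+\cdots$, where $x^0$ contains the $s$ entries of largest modulus, $x^1$ the next $s$, and so on. Then $|x^i|\le s^{-1/2}|x^{i-1}|_1$ for $i\ge1$, so $\sum_{i\ge1}|x^i|\le s^{-1/2}|x|_1$. Moreover,
$$
|x^0|\le\sqrt2\,|Ax^0|\le\sqrt2\,|Ax|+\sqrt3\sum_{i\ge1}|x^i|,
$$
and \eqref{nsp} follows.

If $2^j>K^4$, then $2^jK\le2^{5j/4}$, and \eqref{sam} holds with $\Cal L_j=0$ by \eqref{Ber}. For $2\le2^j\le K^4$, put
$$
n_j:=2^{j+2}K,\qquad d_j:=n_j^2,\qquad s_j:=\lceil2^{-j/2}K^2\rceil\le2^{1-j/2}K^2 .
$$
For $f\in\Cal T_j$, let $x\in\R^{d_j}$ be the vector of values of $f$ on the grid $\frac{2\pi}{n_j}\Z^2$. The spectrum of $f$ lies in $|k|<n_j/2$, so $|x|=n_j\|f\|_2$. Also $f=\chi_{n_j/2}f$, and the kernel of this multiplier is bounded by $Cn_j^2(1+n_j|y|)^{-3}$. Summing this bound over the grid gives $|x|_1\le Cn_j^2\|f\|_1$.

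Let $A_j$ be a restricted isometry of order $s_j$. By \eqref{nsp},
$$
\|f\|_2\le Cn_js_j^{-1/2}\|f\|_1+\sqrt2\,n_j^{-1}|A_jx|.
$$
Since $n_js_j^{-1/2}\le4\cdot2^{5j/4}$, this is \eqref{sam} with $\Cal L_jf:=\sqrt2\,n_j^{-1}A_jx$. Complex entries are counted as pairs of real ones.

With the matrices of Proposition \ref{Prop.rip}(a), we have $d_j/s_j\le16\cdot2^{5j/2}$, and therefore
$$
\sum m_j\le CK^2\sum_{j\ge1}2^{-j/2}(1+j)\le CK^2 .
$$
With the matrices of Proposition \ref{Prop.rip}(b), each entry of $A_jx$ is a multiple of a single Fourier coefficient of $f$. Since $d_j\le16K^{10}$, the total number of these coefficients is at most $C\sum s_j\ln^4d_j\le CK^2\ln^4K$. We take for $S$ the corresponding non-zero wave vectors, their opposites, and all $k$ with $0<|k|<2K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.up}]
Apply Theorem \ref{Th.abs} to the schemes of Lemma \ref{Lem.sam}, with $K$ the least integer such that $K\ge2$ and $K^3\ge C_1G$.
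\end{proof}

\section{Application 2. Reconstruction of the flow}\label{s5}

Definition \ref{Def.det} does not say how to find a solution from its observations. In the method of Azouani, Olson and Titi \cite{AOT}, one solves a copy of the equation which is nudged towards the data. We keep the nudging of the low modes, and use the sparse observations to correct the advecting velocity.

Fix a sampling scheme of order $K\ge3$ and put
$$
p:=1+\frac1{8\ln K}.
$$
Given $\phi$, let $\psi_j$ be the element of least $L^p$ norm among all $f\in\Cal T_j$ with $\Cal L_jf=\Cal L_j\phi_j$. It is unique and depends continuously on $\Cal L_j\phi_j$, because the norm is strictly convex and $\Cal T_j$ is finite-dimensional. It vanishes when $m_j=0$. Thus
$$
\Cal R\phi:=\phi_0+\sum_{j\ge1}\psi_j
$$
is a continuous, positively homogeneous function of the observations of $\phi$, with values in a fixed space of trigonometric polynomials.

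Let $\omega$ be the vorticity of an unknown solution of \eqref{NS}. Consider the equation
\begin{equation}\label{da}
\Dt\tilde\omega+\big(\Cal U(\tilde\omega+\Cal R\phi),\nabla\big)\tilde\omega=\Delta\tilde\omega+\curl g+\mu\phi_0,\qquad \phi:=\omega-\tilde\omega .
\end{equation}
It involves $\omega$ only through its observations. The advecting field is solenoidal and drops out of the enstrophy balance. So the Galerkin method gives a global solution of class \eqref{reg} for any mean-zero initial value in $L^2$ at a time $t_0>0$. We do not claim uniqueness; the next result holds for every such solution.

\begin{theorem}\label{Th.da}
There are constants $c_1$ and $C_3$ with the following property. Let $\Gr(g)\le G$, $K^3\ge C_3G\ln K$ and $\mu=c_1K^2/\ln K$. Then
$$
\|u(t)-\Cal U\tilde\omega(t)\|_2=O(e^{-\mu t/4}),\qquad t\to\infty .
$$
In particular, for $G\ge2$, a force-independent set of at most $CG^{2/3}\ln^5G$ Fourier modes suffices for the reconstruction.
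\end{theorem}

\begin{proof}
Put $X:=\|\nabla\phi\|_p$, $v:=\Cal U(\phi-\Cal R\phi)$, and define $q>2$ by $\frac1q=\frac1p-\frac12$.

We first estimate $v$. Since $\Cal L_j(\phi_j-\psi_j)=0$ and $\|\psi_j\|_p\le\|\phi_j\|_p$, \eqref{sam} and \eqref{Ber} give
$$
\|\phi_j-\psi_j\|_2\le2C_02^{5j/4}\|\phi_j\|_p\le C2^{j/4}K^{-1}X .
$$
By the choice of $p$, we have $(2^jK)^{1-2/q}\le(2^jK)^{2(p-1)}\le C2^{j/4}$. Hence, by \eqref{Ber},
\begin{equation}\label{dec}
\|v\|_q\le C\sum_{j\ge1}2^{j/4}(2^jK)^{-1}\|\phi_j-\psi_j\|_2\le CK^{-2}X,\qquad \|\phi-\phi_0\|_p\le CK^{-1}X.
\end{equation}

The error satisfies
$$
\Dt\phi+\big(\Cal U(\tilde\omega+\Cal R\phi),\nabla\big)\phi+(v,\nabla)\omega=\Delta\phi-\mu\phi+\mu(\phi-\phi_0).
$$
For $\eb>0$, let $r:=(\phi^2+\eb^2)^{1/2}$ and $y(t):=\|r\|_p\ge\eb$. We multiply the equation by $r^{p-2}\phi$ and integrate. The viscous term contributes at least $(p-1)\int r^{p-2}|\nabla\phi|^2$. By H\"older's inequality, this is at least $(p-1)y^{p-2}X^2$. We also have $\int r^{p-2}\phi^2\ge y^p-\eb^p$ and $\|r^{p-2}\phi\|_{p/(p-1)}\le y^{p-1}$. Using \eqref{dec} and dividing by $y^{p-1}$, we arrive at
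$$
y'\le-(p-1)\frac{X^2}y+C\big(\mu K^{-1}+K^{-2}\|\nabla\omega\|_2\big)X-\mu y+\mu\eb .
$$
Maximizing the right-hand side over $X$ gives
$$
y'\le\Big(-\mu+C_4\ln K\,\big(\mu^2K^{-2}+K^{-4}\|\nabla\omega\|_2^2\big)\Big)y+\mu\eb .
$$
Take $c_1=1/(2C_4)$. Then take $C_3$ so large that $6C_4G^2K^{-4}\ln K\le\mu/4$. Applying Gronwall's inequality with \eqref{ens} and letting $\eb\to0$, we find, for large $\tau$ and $t\ge\tau$,
$$
\|\phi(t)\|_p\le e^{\mu/4}e^{-\mu(t-\tau)/4}\|\phi(\tau)\|_p .
$$
Since $p>1$, the operator $\Cal U$ is bounded from $L^p$ to $L^2$, and the first assertion follows. For the second, use Lemma \ref{Lem.sam}(b) with $K$ of order $(G\ln G)^{1/3}$.
\end{proof}

\section{Lower bounds. Arrays of jets}\label{s6}

The lower bounds in \eqref{main} hold already for stationary forces and stationary solutions.

\begin{theorem}\label{Th.low}
There are absolute constants $c>0$ and $G_0$ with the following property. Let $G\ge G_0$, and let a finite set $S=-S\subset\Z^2\setminus\{0\}$ satisfy one of the conditions
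$$
\#S<cG^{2/3}\qquad\text{or}\qquad S\subset\{|k|<cG^{2/5}\}.
$$
Then there is a smooth time-independent force $g$ with $\|g\|_2\le G$ for which \eqref{NS} has two different steady states with the same Fourier coefficients on $S$. In particular, $S$ is not $G$-determining.
\end{theorem}

The second condition gives $N_{\rm low}(G)\ge c'G^{4/5}$, since the disc $\{|k|<cG^{2/5}\}$ contains that many lattice points.

The field $\nabla^\perp\operatorname{Re}(\Theta(x_1)e^{ikx_2})$ is a steady solution of the linearization of \eqref{NS} about a shear flow $(0,U(x_1))$ when $\Theta$ solves the Orr--Sommerfeld equation
\begin{equation}\label{OS}
\Theta''''-2k^2\Theta''+k^4\Theta=ik\big(U\Theta''-U''\Theta-k^2U\Theta\big).
\end{equation}
We need such solutions for a periodic array of jets, uniformly in the distance between the jets.

\begin{lemma}\label{Lem.OS}
There exist an odd real function $V\in C_0^\infty(-\frac14,\frac14)$ and numbers $\sigma>0$, $L_0\ge1$ with the following property. For all $k\in[1,1+\sigma]$, $L\ge L_0$ and $\varkappa\in\R$, there is $a\in(0,8)$ such that \eqref{OS} with
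$$
U(x)=a\sum_{m\in\Z}V(x-mL)
$$
has a non-zero solution satisfying $\Theta(x+L)=e^{i\varkappa}\Theta(x)$.
\end{lemma}

\begin{proof}
Let $V=V_\eta$ be odd and, on $x>0$, a non-negative bump of integral one supported in $(\frac14-\eta,\frac14)$. The small number $\eta$ is fixed below.

\emph{Step 1. Reduction to a real determinant.} In the variables
$$
Y_0=\Theta,\quad Y_1=\Theta',\quad Y_2=\Theta''+ikU\Theta,\quad Y_3=Y_2'-2ikU\Theta',
$$
equation \eqref{OS} becomes a system without derivatives of $U$:
\begin{equation}\label{sys}
\begin{aligned}
&Y_0'=Y_1,&&Y_1'=Y_2-ikUY_0,\\
&Y_2'=Y_3+2ikUY_1,\qquad&&Y_3'=2k^2Y_2-k^4Y_0-3ik^3UY_0 .
\end{aligned}
\end{equation}
We write it as $Y'=(\Cal A_k+U\Cal B_k)Y$, and denote its transfer matrix from $0$ to $\frac14$ by $M_{k,\eta}(a)$.

Since $U$ is real, odd and $L$-periodic, the maps $\Theta(x)\mapsto\overline{\Theta(-x)}$ and $\Theta(x)\mapsto e^{i\varkappa}\overline{\Theta(L-x)}$ take solutions to solutions. A solution fixed by both maps satisfies $\Theta(x+L)=e^{i\varkappa}\Theta(x)$. A solution is fixed by the first map if $Y(0)$ lies in
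$$
E_0:=\R\times i\R\times\R\times i\R .
$$
By uniqueness for ODEs, it is fixed by the second map if on $[\frac14,L-\frac14]$, where $U=0$, it has the form
\begin{equation}\label{out}
\Theta(x)=F(x)+e^{i\varkappa}\overline{F(L-x)},\qquad F(x)=(b_0+b_1x)e^{-kx},\quad b_0,b_1\in\C .
\end{equation}

Let $E_{k,L,\varkappa}\subset\C^4$ be the real subspace formed by the values $Y(\frac14)$ of the functions \eqref{out}. The second term in \eqref{out} and its derivatives are $O(Le^{-L})$ at $x=\frac14$. So, as $k\to1$ and $L\to\infty$, this subspace converges, uniformly in $\varkappa$, to the space of Cauchy data of the functions $(b_0+b_1x)e^{-x}$. The limit is the kernel of $Q=(Q_1,Q_2):\C^4\to\C^2$, where
$$
Q_1Y:=Y_3-3Y_1-2Y_0,\qquad Q_2Y:=Y_2+2Y_1+Y_0 .
$$
Hence $E_{k,L,\varkappa}$ is the kernel of a real-linear map $Q_{k,L,\varkappa}:\C^4\to\C^2$ which tends to $Q$. It suffices to find a zero of the continuous real function
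$$
d(a):=\det\big(Q_{k,L,\varkappa}M_{k,\eta}(a)|_{E_0}\big),
$$
computed in fixed real bases of the four-dimensional spaces $E_0$ and $\C^2$.

\emph{Step 2. The limit.} As $\eta\to0$ and $k\to1$, we have $M_{k,\eta}(a)\to e^{a\Cal B_1}e^{\Cal A_1/4}$. Indeed, conjugation by $\exp(\Cal B_k\int_0^xU)$ turns \eqref{sys} on $[\frac14-\eta,\frac14]$ into a system with bounded coefficients. Explicitly,
$$
e^{a\Cal B_1}Y=\big(Y_0,\ Y_1-iaY_0,\ Y_2+2iaY_1+a^2Y_0,\ Y_3-3iaY_0\big).
$$
Therefore
$$
Q_1e^{a\Cal B_1}Y=Q_1Y,\qquad Q_2e^{a\Cal B_1}Y=Q_2Y+2ia(Y_1-Y_0)+a^2Y_0 .
$$
We parametrize $E_0$ by the Cauchy data at zero of the symmetric solutions for $U=0$ and $k=1$, namely
$$
\Theta(x)=\big(b_0+b_1(x-\tfrac14)\big)e^x+\big(\bar b_0-\bar b_1(x+\tfrac14)\big)e^{-x},\qquad b_0,b_1\in\C .
$$
At $x=\frac14$ we have $Q_1Y=-4e^{1/4}b_0$. If $b_0=0$, then at the same point
$$
Q_2Y=4e^{1/4}b_1,\qquad Y_1-Y_0=e^{1/4}b_1,\qquad Y_0=-\tfrac12e^{-1/4}\bar b_1 .
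$$
So the limit map is block triangular. Its first diagonal block does not depend on $a$, and its second is
$$
b_1\mapsto(4+2ia)e^{1/4}b_1-\tfrac12a^2e^{-1/4}\bar b_1 .
$$
Thus $d(a)$ converges to a non-zero constant multiple of
$$
(16+4a^2)e^{1/2}-\tfrac14a^4e^{-1/2}.
$$
This expression is positive at $a=0$. It is negative at $a=8$, because $272e<1024$. Choose $\eta$ and $\sigma$ small and $L_0$ large. Then $d(0)d(8)<0$ for all admissible $k$, $L$ and $\varkappa$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.low}]
Let $J\ge1$ be an integer and let $\lambda\ge L_0J$. For integers $n\in[\lambda,(1+\sigma)\lambda]$ and $0\le j<J$, consider the pairwise disjoint sets
$$
\Sigma_{j,n}:=\{(k_1,n)\in\Z^2:\ k_1\equiv j\ (\mathrm{mod}\ J)\}.
$$
Apply Lemma \ref{Lem.OS} with $k=n/\lambda$, $L=2\pi\lambda/J$ and $\varkappa=2\pi j/J$, and put
$$
u:=\big(0,\lambda U(\lambda x_1)\big),\qquad w:=\nabla^\perp\operatorname{Re}\big(\Theta(\lambda x_1)e^{inx_2}\big).
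$$
Both fields are smooth and belong to $H$. The field $w$ is non-zero, and its spectrum lies in $\Sigma_{j,n}\cup(-\Sigma_{j,n})$. Let $\Pi$ be the Leray projector. By \eqref{OS} and the scaling of the Navier--Stokes system,
$$
(u,\nabla)u=0,\qquad -\Delta w+\Pi\big((u,\nabla)w+(w,\nabla)u\big)=0 .
$$
Consequently, $u+\eb w$ and $u-\eb w$ are steady states of \eqref{NS} with the same force
$$
g=-\Delta u+\eb^2\,\Pi(w,\nabla)w .
$$
We have $\|\Delta u\|_2^2=a^2\lambda^6L^{-1}\|V''\|_{L^2(\R)}^2$. So, for small $\eb>0$,
$$
\|g\|_2^2\le C_*J\lambda^5
$$
with an absolute constant $C_*$. The conclusion of the theorem therefore holds whenever $C_*J\lambda^5\le G^2$ and $S$ misses one of the sets $\Sigma_{j,n}$.

First take $\lambda=L_0J$, with $J$ the largest integer such that $C_*L_0^5J^6\le G^2$. For large $G$ there are at least $\frac12\sigma\lambda J\ge cG^{2/3}$ disjoint sets $\Sigma_{j,n}$. A set $S$ with fewer elements misses one of them.

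Next take $J=1$ and $\lambda=(G^2/C_*)^{1/5}$. For large $G$ there is an admissible $n$, and the set $\Sigma_{0,n}$ lies outside the disc $\{|k|<\lambda\}$. This covers the second case, and the theorem is proved.
\end{proof}

\section{Concluding remarks}\label{s7}

\begin{remark}
The last proof also shows where the determining modes must lie. For $cG^{1/3}\le\lambda\le cG^{2/5}$, with $c$ small, we may take $J$ of order $G^2\lambda^{-5}$, up to a constant factor. So every $G$-determining set contains at least $c'G^2\lambda^{-4}$ wave vectors with $|k_2|$ comparable to $\lambda$. This is the number of active cells mentioned in the introduction. We have not tried to match this density shell by shell. Our set reaches frequencies of order $G^{5/3}$, and only its total size is nearly optimal.
\end{remark}

\begin{remark}
Several questions are left open. For the lowest modes, Theorem \ref{Th.low} and \cite{JT} place the exponent between $4/5$ and $1$. We do not know whether the logarithm in Theorem \ref{Th.up}(b) is necessary, or whether the lower bound $cG^{2/3}$ extends from Fourier modes to arbitrary functionals. Our sets come from a random choice, and we have no explicit construction. The method gives nothing for determining nodes, because a sparse set of point values cannot satisfy \eqref{sam}.
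\end{remark}

\begin{remark}
Periodicity enters the upper bounds through the enstrophy balance \eqref{ens} and through the absence of boundary terms in the vorticity equation. Both are lost under the Dirichlet boundary conditions considered in \cite{XKSZ}. It would be interesting to know whether, in that case too, the number of force-independent determining functionals can be brought down to the order of the known bound for the dimension of the attractor.
\end{remark}

\end{document}
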